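\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\dR}{\mathbb R}
\newcommand{\dC}{\mathbb C}
\newcommand{\dN}{\mathbb N}
\newcommand{\dT}{\mathbb T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\sfs}{\mathsf s}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Elliptic operators with the same Weyl function]
{Elliptic operators with the same Weyl function and different spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

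\begin{abstract}
It is shown that a uniformly elliptic operator $-\dv a\nabla$ with bounded measurable coefficients in dimension $n\geq 3$ is not determined by its Weyl function, not even up to unitary equivalence. On every bounded Lipschitz domain we construct uncountably many such operators which coincide with the Laplacian outside a prescribed ball, have the same Dirichlet-to-Neumann map on the whole boundary for all values of the spectral parameter, and have pairwise different sequences of Dirichlet eigenvalues. Thus Gel'fand's inverse problem has a negative answer in this class. Measurements outside the ball do not distinguish these operators under any boundary condition, however it depends on the spectral parameter.
\end{abstract}

\maketitle

\section{Introduction}

Consider on a bounded Lipschitz domain $\Omega\subset\dR^n$ the differential expression
\begin{equation}\label{ell}
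\ell=-\sum_{j,k=1}^n\partial_j\,a_{jk}\,\partial_k,
\end{equation}
where the matrix $a=(a_{jk})$ is real, symmetric and measurable, and $C^{-1}\leq a\leq C$ for some $C>0$. Let $T_D$ be the Dirichlet realization of $\ell$ in $L^2(\Omega)$. For $\lambda\in\rho(T_D)$ the Dirichlet-to-Neumann map is given by
\begin{equation}\label{dtn}
\Lambda(\lambda)f\vert_{\partial\Omega}=\frac{\partial f}{\partial\nu_\ell}\Big\vert_{\partial\Omega},
\qquad f\in H^1(\Omega),\quad(\ell-\lambda)f=0.
\end{equation}
This paper deals with a question which goes back to I.M.~Gel'fand \cite{Ge57}: does the function $\lambda\mapsto\Lambda(\lambda)$ determine $\ell$? A volume preserving change of variables which fixes the boundary leaves $\Lambda$ unchanged and replaces $T_D$ by a unitarily equivalent operator. One therefore expects at least that $\Lambda$ determines $T_D$ up to unitary equivalence.

In extension theory $\Lambda$ appears, after a normalization, as the Weyl function $M$ of a boundary triple. J.~Behrndt \cite{B08} solved elliptic problems with a nonlinear function $\tau(\lambda)$ in the boundary condition by realizing $\tau$ as a second Weyl function. The solution is
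\begin{equation*}
f=(T_D-\lambda)^{-1}g-\gamma(\lambda)\bigl(M(\lambda)+\tau(\lambda)\bigr)^{-1}\gamma(\bar\lambda)^*g,
\end{equation*}
where $\gamma$ is the Poisson operator, so the interaction of $\ell$ with any boundary condition is governed by $M$. The abstract realizations in \cite{B08} need not be minimal, and such realizations are far from unique. Our question is whether a realization by an elliptic differential operator is unique.

For regular coefficients the answer is affirmative. The boundary control method of M.I.~Belishev and Y.~Kurylev \cite{Be87,BK92}, together with D.~Tataru's unique continuation theorem \cite{T95}, recovers a smooth Riemannian metric up to isometry. This was extended to metrics of Zygmund class $C^2_*$ in \cite{AKKLT04}. For Lipschitz coefficients J.~Behrndt and J.~Rohleder \cite{BR12} proved that $\Lambda$, even on a part of the boundary, determines $T_D$ up to unitary equivalence; see also \cite{BR15,O18}. In the plane a bounded measurable conductivity is determined by $\Lambda(0)$ up to a change of variables \cite{ALP05}.

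For $n\geq 3$ unique continuation fails below the Lipschitz class \cite{P63,M74}, and there are compactly supported eigenfunctions \cite{F01}. This obstructs the known proofs, but it does not produce two operators with the same data. The counterexamples known to us give up uniform ellipticity, part of the boundary, or all frequencies but one. The cloaks in \cite{GLU03,GKLU07} have degenerate coefficients, the H\"older continuous examples in \cite{DKN20} concern partial data, and those in \cite{DHKN24} concern one fixed nonzero frequency. Closest to our work is a preprint of OpenAI \cite{OAI26}, where two bounded measurable scalar conductivities in three dimensions with the same map $\Lambda(0)$ are constructed. We quote that preprint from memory, and none of its results is used below.

Our main result, Theorem~\ref{main}, shows that uniqueness fails for uniformly elliptic coefficients even if the whole boundary and all frequencies are available. For $n\geq 3$ and any ball $B$ with $\overline B\subset\Omega$ we construct expressions $\ell^\sigma$, $\sigma\in\{+,-\}^\dN$, of the form \eqref{ell} which equal $-\Delta$ outside $B$ and satisfy
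\begin{equation*}
\Lambda^\sigma(\lambda)=\Lambda^{\sigma'}(\lambda),\qquad\lambda\in\rho(T_D^\sigma)\cap\rho(T_D^{\sigma'}),
\end{equation*}
although $T_D^\sigma$ and $T_D^{\sigma'}$ have different eigenvalue sequences whenever $\sigma\neq\sigma'$. In particular, the theorem of \cite{BR12} does not extend to bounded measurable coefficients. Since the spectra differ, the examples cannot be explained by changes of variables or gauge transformations. They also give nonuniqueness for the wave equation observed for all times; see Corollary~\ref{wave}.

The construction rests on a coefficient for which averaging over a family of fibres is an orthogonal projection both in $L^2$ and for the energy. The space of fibres is a two-dimensional tree with four main branches. Towards the ends of the tree the fibres shrink to the points of a Cantor set, and towards the root they spread evenly over a closed surface. The tree has symmetries which are not induced by isometries of the medium and cannot be observed from outside at any frequency. We place potentials on the four branches of the Cantor set in the order $+,-,-,+$ or in the order $-,+,+,-$. The two operators are equivalent on even functions and have different lowest eigenvalues on odd functions. Finally the singular potentials are absorbed into the principal coefficients.

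Several ideas are borrowed. From \cite{OAI26}, as we recall it, we take the use of nested branching to make solutions constant on a Cantor set, and the multiplication of the conductivity by the square of a function which is harmonic off that set. A similar conformal factor is used in \cite{DKN20}. The twisting of squares on decreasing scales is the mixing mechanism of N.~Depauw \cite{D03}, see also \cite{ACM19}, and the comparison of the two operators is a transplantation in the spirit of P.~Buser \cite{Bu86}. What is new is a single coefficient in which these devices work exactly for all $\lambda$ at once, and the resulting change of the spectrum.

Section~\ref{sec2} contains a criterion for two operators to have the same Weyl function. The three-dimensional model is constructed in Section~\ref{sec3}. In Section~\ref{sec4} we prove the main theorem and apply it to $\lambda$-dependent boundary conditions and to the wave equation.

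\section{Weyl functions and hidden parts of elliptic operators}\label{sec2}

A matrix function $a$ with the properties stated after \eqref{ell} will be called a \emph{coefficient}. We write
\begin{equation*}
\fa[u,v]=\int a\nabla u\cdot\nabla\bar v\,dx,\qquad \fa[u]=\fa[u,u],
\end{equation*}
where the integral extends over the domain under consideration. A function $f\in H^1(\Omega)$ solves $(\ell-\lambda)f=g$ if $\fa[f,\varphi]-\lambda(f,\varphi)=(g,\varphi)$ for all $\varphi\in H_0^1(\Omega)$. Its conormal derivative in $H^{-1/2}(\partial\Omega)$ is defined by Green's formula and depends only on $f$ and $a$ near $\partial\Omega$. The operator $T_D$ corresponds to the form $\fa$ on $H_0^1(\Omega)$. In the smooth setting of \cite[Proposition~4.1]{B08} the Weyl function is
\begin{equation*}
M(\lambda)=\iota_+\bigl(\Lambda(\lambda_0)-\Lambda(\lambda)\bigr)\iota_-^{-1}
\end{equation*}
with a fixed real $\lambda_0\in\rho(T_D)$ and fixed isomorphisms $\iota_\pm:H^{\pm1/2}(\partial\Omega)\to L^2(\partial\Omega)$. We work directly with $\Lambda$.

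\begin{definition}\label{hidden}
Let $a$ be a coefficient on a ball $B$. An orthogonal projection $P$ in $L^2(B)$ is \emph{hidden} for $a$ if it maps $H^1(B)$ into $H_0^1(B)$ and
\begin{equation*}
\fa[Pu,v]=\fa[u,Pv],\qquad u,v\in H^1(B).
\end{equation*}
\end{definition}

The restriction of $\fa$ to $H^1(B)\cap\ran P$ then defines a positive operator with compact resolvent in $\ran P$. The number of its eigenvalues not exceeding $\lambda$, counted with multiplicity, is denoted by $N_P(\lambda)$.

\begin{definition}\label{related}
Let $P$ and $P'$ be hidden for the coefficients $a$ and $a'$ on $B$. The pairs $(a,P)$ and $(a',P')$ are \emph{related} if there is a unitary operator $U$ in $L^2(B)$ such that $U-I$ and $U^{-1}-I$ map $H^1(B)$ into $H_0^1(B)$, $UP=P'U$, and
\begin{equation*}
\fa'[Uu]=\fa[u],\qquad u\in H^1(B)\cap\ker P.
\end{equation*}
\end{definition}

From $\fa[P1]=\fa[1,P1]=0$ we get $P1=0$, and then $\fa'[U1]=0$ gives $U1=1$. Hence the closed graph theorem and Poincar\'e's inequality imply
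\begin{equation}\label{scale}
\Vert\nabla Lu\Vert_{L^2(B)}\leq C\Vert\nabla u\Vert_{L^2(B)},\qquad L\in\{P,\ U-I,\ U^{-1}-I\}.
\end{equation}
This estimate is invariant under dilations.

\begin{proposition}\label{criterion}
Let $\Omega\subset\dR^n$ be open and $\overline B\subset\Omega$. Let $a$ and $a'$ be coefficients on $\Omega$ which agree outside $B$, and assume that $(a\vert_B,P)$ and $(a'\vert_B,P')$ are related. Then the following holds.
\begin{enumerate}
\item[\rm(i)] Let $\lambda\in\dC$ and let $g\in L^2(\Omega)$ vanish in $B$. For every solution $f\in H^1(\Omega)$ of $(\ell-\lambda)f=g$ there is a solution $f'\in H^1(\Omega)$ of $(\ell'-\lambda)f'=g$ with $f'=f$ outside $B$.
\item[\rm(ii)] For each bounded Borel function $\phi$ the compressions of $\phi(T_D)$ and $\phi(T_D')$ onto $L^2(\Omega\setminus B)$ coincide.
\item[\rm(iii)] If $\Omega$ is bounded, the difference of the eigenvalue counting functions of $T_D$ and $T_D'$ is $N_P-N_{P'}$.
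\end{enumerate}
\end{proposition}

\begin{proof}
Extend $P$ and $P'$ by zero, and $U$ by the identity, on $L^2(\Omega\setminus B)$. These operators preserve $H^1(\Omega)$ and $H_0^1(\Omega)$, and the identities in Definitions~\ref{hidden} and~\ref{related} remain true on $\Omega$.

In (i) put $f_0=(I-P)f$ and $f'=Uf_0$. Then $f'\in\ker P'$ and $f'=f$ outside $B$. For $\varphi\in H_0^1(\Omega)$ the function $\psi=U^{-1}(I-P')\varphi$ belongs to $H_0^1(\Omega)\cap\ker P$ and equals $\varphi$ outside $B$. Therefore
\begin{equation*}
\fa'[f',\varphi]-\lambda(f',\varphi)=\fa[f_0,\psi]-\lambda(f_0,\psi)
=\fa[f,\psi]-\lambda(f,\psi)=(g,\varphi).
\end{equation*}

The projections $P$ and $P'$ reduce $T_D$ and $T_D'$, and $U$ intertwines the parts in $\ker P$ and $\ker P'$. Both kernels contain $L^2(\Omega\setminus B)$, where $U$ is the identity. The remaining parts have the counting functions $N_P$ and $N_{P'}$. This proves (ii) and (iii).
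\end{proof}

\section{Construction of a coefficient with hidden symmetries}\label{sec3}

The aim of this section is the next theorem. Its proof is completed in Section~\ref{sec34}.

\begin{theorem}\label{model}
There exist a ball $B\subset\dR^3$, a compact set $K\subset B$, a coefficient $a_0$ on $B$, projections $P$ and $Q$ hidden for $a_0$ with ranges in $L^2(K)$ and $PQ=0$, and a real H\"older continuous function $h\in H^1(B)\cap\ran Q$ with the following properties. For all sufficiently small real $\eps$, multiplication by $c_\eps=1+\eps h$ is an isomorphism of $H^1(B)$, and the forms $\fb_\eps$ defined by
\begin{equation}\label{bdef}
\fb_\eps[c_\eps u]=\int_B c_\eps^2\,a_0\nabla u\cdot\nabla\bar u\,dx,\qquad u\in H^1(B),
\end{equation}
satisfy:
\begin{enumerate}
\item[\rm(i)] $\fb_\eps[Pu,v]=\fb_\eps[u,Pv]$ for $u,v\in H^1(B)$;
\item[\rm(ii)] $\fb_{-\eps}[(I-2Q)u]=\fb_\eps[u]$ for $u\in H^1(B)\cap\ker P$;
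\item[\rm(iii)] the lowest eigenvalue $\kappa(\eps)$ of the restriction of $\fb_\eps$ to $\ran P$ is differentiable at $0$ and $\kappa'(0)<0$.
\end{enumerate}
\end{theorem}

\subsection{A partition into twisted boxes}\label{sec31}

Let $S=[-1,1]^2$, with points $p=(s,y)$, and let $Y=[0,1]\times S$, with points $(t,s,y)$. Parametrize $\partial S$ counterclockwise by arc length, $\vartheta\mapsto e(\vartheta)$, and define $\Phi_t:S\to S$ by
\begin{equation*}
\Phi_t\bigl(\varrho\,e(\vartheta)\bigr)=\varrho\,e(\vartheta+2t),\qquad \varrho,t\in[0,1].
\end{equation*}
The area element is $\varrho\,d\varrho\,d\vartheta$, so $\Phi_t$ preserves area. The map $(t,p)\mapsto(t,\Phi_tp)$ is bi-Lipschitz on $Y$. Moreover $\Phi_0=I$ and $\Phi_1(s,y)=(-y,s)$. We fix
\begin{equation*}
D=\begin{pmatrix}1&0\\0&2\end{pmatrix},\quad \Pi=DS,\quad \theta=\frac9{10},\quad r=\frac\theta2,\quad s_i=\frac{2i-5}4,\quad i=1,\dots,4,
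\end{equation*}
and write points of $\dR^3$ as $(x,z)$ with $x\in\dR^2$.

\smallskip\noindent\emph{The tree.}
The map
\begin{equation*}
\eta_\emptyset(t,p)=\bigl((1-(1-\theta)t)\,D\Phi_tp,\ 1-(1-r)t\bigr)
\end{equation*}
parametrizes the frustum with top $\Pi\times\{1\}$ and bottom $\theta\Pi\times\{r\}$. Consider the similarities
\begin{equation*}
\Sigma_i(x_1,x_2,z)=(-rx_2,\ 2\theta s_i+rx_1,\ rz),
\end{equation*}
and for a word $w=i_1\dots i_k$ in the letters $1,\dots,4$ put $\eta_w=\Sigma_{i_1}\cdots\Sigma_{i_k}\eta_\emptyset$. Substitution shows
\begin{equation}\label{treeglue}
\eta_{wi}(0,s,y)=\eta_w(1,s_i+s/4,y).
\end{equation}
Thus the bottom of each frustum is tiled by the tops of its four children. Since the frusta taper, the children are disjoint below their tops. The frusta accumulate at a Cantor set $\Gamma\subset\{z=0\}$, whose points we identify with infinite words. Let $\Gamma_i$ consist of the words with first letter $i$.

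\smallskip\noindent\emph{The layers.}
Let $Z:[-1,1]\to[-1,1]$ be a continuous function which maps each of the four intervals $[s_i-\frac14,s_i+\frac14]$ affinely onto $[-1,1]$. Put
\begin{equation*}
G(s,y)=(s,Z(y)),\qquad F_j=G(\Phi_1G)^jD^{-1}:\Pi\to S,\qquad j\geq0.
\end{equation*}
The map $F_j$ is continuous, and $\Pi$ is tiled by $4^{j+1}$ congruent rectangles, each of which is mapped affinely onto $S$. Since $(\Phi_1G)^2(s,y)=(-Z(s),-Z(y))$, both sides of these rectangles are comparable to $2^{-j}$. For each of the affine inverse branches $\iota:S\to\Pi$ of $F_j$ define
\begin{equation*}
\eta_{j,\iota}(t,p)=\bigl(\zeta_j(t)\,\iota(\Phi_t^{-1}p),\ \zeta_j(t)\bigr),\qquad \zeta_j(t)=2-2^{-j}+2^{-j-1}t.
\end{equation*}
For fixed $j$ the images of these maps tile the layer
\begin{equation*}
\bigl\{(zx,z):x\in\Pi,\ \zeta_j(0)\leq z\leq\zeta_j(1)\bigr\}.
\end{equation*}
The point $(\zeta_j(t)x,\zeta_j(t))$ has the coordinates $t$ and $p=\Phi_tF_j(x)$, so the coordinates are continuous on the whole layer. If $g$ runs through the four inverse branches of $G$, then the maps $\eta_{0,\iota}(0,\cdot)$ and $\eta_{j+1,\iota'}(0,\cdot)$ are exactly the maps
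\begin{equation}\label{layerglue}
p\mapsto\eta_\emptyset(0,g(p))\qquad\text{and}\qquad p\mapsto\eta_{j,\iota}(1,g(p)),
\end{equation}
respectively. Note that the branches $g$ preserve $s$ and divide the $y$-interval into four equal parts.

\smallskip\noindent\emph{Doubling.}
The closure of the union of all frusta and layers has the form
\begin{equation*}
X=\bigl\{(x,z):x\in2\Pi,\ \beta(x)\leq z\leq2\bigr\}.
\end{equation*}
The graph of $\beta$ consists of $\Gamma$ and the lateral surfaces of the frusta and layers. Each function $\max\{\beta,r^k\}$ is continuous and piecewise affine, with slopes bounded independently of $k$ because the frusta are similar. Hence $\beta$ is Lipschitz. Therefore the shears $\pi_\pm(x,z)=(x,\pm(z-\beta(x)))$ are volume preserving bi-Lipschitz maps of $X$ onto the upper and the lower half of
\begin{equation*}
K=\bigl\{(x,z):x\in2\Pi,\ |z|+\beta(x)\leq2\bigr\}.
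\end{equation*}
They agree on the graph of $\beta$ and fix $\Gamma$, which lies in the interior $K^\circ$ of $K$. Let $B$ be an open ball containing $K$.

In the following the index $\alpha$ runs through all finite words $w$ and all symbols $\langle j\rangle$, $j\geq0$. We set
\begin{equation*}
\Xi_w=\{\pi_\pm\eta_w\},\quad\delta_w=r^{|w|},\qquad
\Xi_{\langle j\rangle}=\{\pi_\pm\eta_{j,\iota}\}_{\pm,\iota},\quad\delta_{\langle j\rangle}=2^{-j}.
\end{equation*}
The \emph{boxes} $\xi(Y)$, $\xi\in\Xi_\alpha$, have disjoint interiors and form a locally finite cover of $K^\circ\setminus\Gamma$. The maps $\delta_\alpha^{-1}\xi$ are bi-Lipschitz with a common constant. Since $\Phi_t$ preserves area, the Jacobian of $\xi\in\Xi_\alpha$ satisfies
\begin{equation}\label{jac}
|\det\xi'(t,s,y)|=m_\alpha(t)
\end{equation}
with a function $m_\alpha$ which does not depend on $s$, $y$ or $\xi$. For a word $w$ it depends only on the length $|w|$.

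We define $a_0=I$ outside $K$ and $a_0\circ\xi=\delta_\alpha^{-2}\,\xi'(\xi')^\top$ for $\xi\in\Xi_\alpha$. This is a coefficient, and
\begin{equation}\label{energy}
\int_Ka_0\nabla u\cdot\nabla\bar v
=\sum_\alpha\delta_\alpha^{-2}\sum_{\xi\in\Xi_\alpha}\int_Y\nabla(u\circ\xi)\cdot\nabla(\bar v\circ\xi)\,m_\alpha(t)\,dt\,ds\,dy.
\end{equation}

\subsection{Averaging and two hidden projections}

A family $v=(v_\alpha)$ of functions on $[0,1]\times[-1,1]$ will be identified with the function on $K$ given by
\begin{equation*}
v(\xi(t,s,y))=v_\alpha(t,s),\qquad\xi\in\Xi_\alpha.
\end{equation*}
Let $\cV$ be the closed subspace of $L^2(K)$ formed by these functions. By \eqref{jac} the orthogonal projection $E$ of $L^2(B)$ onto $\cV$ is
\begin{equation*}
(Eu)_\alpha(t,s)=\frac1{2\,\#\Xi_\alpha}\sum_{\xi\in\Xi_\alpha}\int_{-1}^1u(\xi(t,s,y))\,dy.
\end{equation*}
We call a family \emph{regular} if $v_\alpha$ is Lipschitz with constant $O(\delta_\alpha)$ and the matching conditions
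\begin{equation}\label{match}
\begin{gathered}
v_{wi}(0,s)=v_w(1,s_i+s/4),\\
v_{\langle0\rangle}(0,s)=v_\emptyset(0,s),\qquad v_{\langle j+1\rangle}(0,s)=v_{\langle j\rangle}(1,s)
\end{gathered}
\end{equation}
are satisfied.

\begin{lemma}\label{regular}
A regular family extends to a Lipschitz function on $B$ which is constant outside $K^\circ$. If $u$ is Lipschitz on $B$, then $Eu$ is regular and its extension agrees with $u$ on $\Gamma$.
\end{lemma}

\begin{proof}
Let $v$ be regular. The coordinates $(t,s)$ are continuous on each frustum and on each layer. So \eqref{treeglue}, \eqref{layerglue} and \eqref{match} show that $v$ is continuous on $K^\circ\setminus\Gamma$. It is Lipschitz on each box with a uniform constant.

The oscillation of $v$ on the boxes of all words beginning with $w$ is $O(r^{|w|})$, and its oscillation on all layers with index at least $j$ is $O(2^{-j})$. Hence $v$ extends continuously to $\Gamma$, and by a constant to $B\setminus K^\circ$. The extension is uniformly Lipschitz along every segment which is not contained in $\{z=0\}$, since such a segment meets $\Gamma$ at most once and $v$ is constant outside $K^\circ$. By continuity it is Lipschitz on $B$.

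If $u$ is Lipschitz, then $u\circ\xi$ has Lipschitz constant $O(\delta_\alpha)$, and so does $(Eu)_\alpha$. The conditions \eqref{match} follow by averaging \eqref{treeglue} and \eqref{layerglue}. The two boxes of a word $w$ lie within distance $O(r^{|w|})$ of every point of $\Gamma$ which begins with $w$. This gives $Eu=u$ on $\Gamma$.
\end{proof}

We now introduce two symmetries of $\cV$. Let $\bar w$ arise from $w$ by replacing every letter $i$ by $5-i$, and let $i^*=i\pm2\in\{1,\dots,4\}$. For $\alpha=\emptyset$ and $\alpha=\langle j\rangle$ put
\begin{equation*}
(Rv)_\alpha(t,s)=v_\alpha(t,-s),\qquad (Jv)_\alpha(t,s)=v_\alpha(t,s-\sgn s),
\end{equation*}
and for nonempty words put
\begin{equation*}
(Rv)_w(t,s)=v_{\bar w}(t,-s),\qquad (Jv)_{iw}(t,s)=v_{i^*w}(t,s).
\end{equation*}
Then $R$ and $J$ are commuting unitary involutions of $\cV$. We call $v$ \emph{even} if $Rv=v$ and \emph{odd} if $Rv=-v$. The operator $R$ preserves regularity. The operator $J$ preserves the regularity of even families: it respects \eqref{match} because $s_i-\sgn s_i=s_{i^*}$, and for even $v$ we have
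\begin{equation}\label{jeven}
(Jv)_\alpha(t,s)=v_\alpha(t,1-|s|),\qquad\alpha=\emptyset,\ \langle j\rangle.
\end{equation}
Neither operation changes the constant value outside $K^\circ$. On $\Gamma$ they act by the substitutions $\omega\mapsto\bar\omega$ and $i\omega\mapsto i^*\omega$ of infinite words. We denote the corresponding operators on functions on $\Gamma$ again by $R$ and $J$. Define
\begin{equation}\label{pq}
P=\tfrac12(I-R)E,\qquad Q=\tfrac14(I-J)(I+R)E.
\end{equation}
These are orthogonal projections in $L^2(B)$ with ranges in $L^2(K)$, and $PQ=0$.

\begin{lemma}\label{pqlemma}
The projections $P$ and $Q$ are hidden for $a_0$. They map Lipschitz (continuous) functions $u$ to Lipschitz (continuous) functions which vanish outside $K^\circ$, and
\begin{equation}\label{pqtrace}
(Pu)\vert_\Gamma=\tfrac12(I-R)(u\vert_\Gamma),\qquad (Qu)\vert_\Gamma=\tfrac14(I-J)(I+R)(u\vert_\Gamma).
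\end{equation}
\end{lemma}

\begin{proof}
For Lipschitz $u$ the families $Pu$ and $Qu$ are regular and have the value zero outside $K^\circ$. So Lemma~\ref{regular} gives the mapping property and \eqref{pqtrace}. The case of continuous $u$ follows by uniform approximation on $K$.

Let $u$ be Lipschitz and let $v$ be regular. Then $\partial_y(v\circ\xi)=0$, the weight in \eqref{energy} depends only on $\alpha$ and $t$, and the averaging commutes with $\partial_t$ and $\partial_s$. Hence $\fa_0[u,v]=\fa_0[Eu,v]$, where $Eu$ is extended as in Lemma~\ref{regular}. Again by \eqref{energy}, the form $\fa_0$ is invariant under $R$ on regular families and under $J$ on even regular families. It follows that
\begin{equation*}
\fa_0[Pu,v]=\fa_0[Pu,Pv],\qquad\fa_0[Qu,v]=\fa_0[Qu,Qv]
\end{equation*}
for all Lipschitz $u$ and $v$. In particular $\fa_0[Pu]\leq\fa_0[u]$ and $\fa_0[Qu]\leq\fa_0[u]$. Since Lipschitz functions are dense in $H^1(B)$, both projections are hidden.
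\end{proof}

\subsection{A function which is harmonic off the Cantor set}

Let $\mu$ be the probability measure on $\Gamma$ which gives mass $4^{-|w|}$ to the set of words beginning with $w$. It is invariant under both substitutions. Let $\chi=1$ on $\Gamma_1\cup\Gamma_4$ and $\chi=-1$ on $\Gamma_2\cup\Gamma_3$, so that
\begin{equation}\label{chi}
R\chi=\chi,\qquad J\chi=-\chi.
\end{equation}

\begin{lemma}\label{measure}
For all Lipschitz functions $\varphi$ and $i=1,\dots,4$ we have
\begin{equation*}
\Bigl|\int_{\Gamma_i}\varphi\,d\mu\Bigr|\leq C\Vert\varphi\Vert_{W^{1,4/3}(B)}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\xi_w=\pi_+\eta_w$ and let $\varphi_w$ be the mean of $\varphi\circ\xi_w(0,\cdot)$ over $S$. By \eqref{treeglue} the mean of $\varphi\circ\xi_w(1,\cdot)$ is $\frac14\sum_l\varphi_{wl}$. Therefore
\begin{equation*}
\Bigl|\frac14\sum_{l=1}^4\varphi_{wl}-\varphi_w\Bigr|\leq Cr^{-2|w|}\int_{\xi_w(Y)}|\nabla\varphi|.
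\end{equation*}
The sum of $4^{-k}\varphi_w$ over the words of length $k$ with first letter $i$ tends to $\int_{\Gamma_i}\varphi\,d\mu$. By telescoping we obtain
\begin{equation*}
\Bigl|\int_{\Gamma_i}\varphi\,d\mu-\frac{\varphi_i}4\Bigr|\leq C\int_Bq\,|\nabla\varphi|,
\end{equation*}
where $q=(4r^2)^{-k}=\theta^{-2k}$ on the boxes $\xi_w(Y)$ with $|w|=k$, and $q=0$ elsewhere. These boxes have total volume $O((4r^3)^k)=O((\theta^3/2)^k)$. Since $2\theta^5>1$, we get
\begin{equation*}
\int_Bq^4\leq C\sum_k(2\theta^5)^{-k}<\infty.
\end{equation*}
It remains to use H\"older's inequality and the trace estimate $|\varphi_i|\leq C\Vert\varphi\Vert_{W^{1,1}(B)}$.
\end{proof}

Taking $\varphi=|u|^2$ and using $H^1(B)\subset L^4(B)$ we find
\begin{equation}\label{trace}
\int_\Gamma|u|^2\,d\mu\leq C\Vert u\Vert_{H^1(B)}^2.
\end{equation}
Hence $u\mapsto u\vert_\Gamma$ extends to a bounded map from $H^1(B)$ to $L^2(\mu)$, and \eqref{pqtrace} holds on $H^1(B)$. For continuous functions in $H^1(B)$ this trace is the ordinary restriction, as mollification shows.

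We shall use two classical facts. Weak solutions of $-\dv a\nabla u-\kappa u=\dv F$ with $F\in L^4$ in three dimensions are locally H\"older continuous \cite[Theorem~8.24]{GT}. For $F=0$, a nonnegative solution in a connected open set is either positive or identically zero, by Harnack's inequality \cite[Theorem~8.20]{GT}.

\begin{lemma}\label{hlemma}
There is a real H\"older continuous function $h\in H^1(B)$ with $Qh=h$ and
\begin{equation}\label{heq}
\fa_0[h,\varphi]=\int_\Gamma\chi\bar\varphi\,d\mu,\qquad\varphi\in H^1(B).
\end{equation}
On $\Gamma$ it satisfies $Rh=h$ and $Jh=-h$.
\end{lemma}

\begin{proof}
By \eqref{trace} there is a unique $h\in H_0^1(B)$ which satisfies \eqref{heq} for all $\varphi\in H_0^1(B)$, and it is real. For arbitrary $\varphi\in H^1(B)$ we obtain from \eqref{pqtrace} and \eqref{chi}
\begin{equation*}
\fa_0[Qh,\varphi]=\fa_0[h,Q\varphi]=\int_\Gamma\chi\,\overline{Q\varphi}\,d\mu=\int_\Gamma\chi\bar\varphi\,d\mu.
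\end{equation*}
By uniqueness $Qh=h$, and \eqref{heq} holds for all $\varphi\in H^1(B)$. Lemma~\ref{measure} and duality show that $\chi\mu=\dv F$ in $B$ for some $F\in L^4(B)$. So $h$ is locally H\"older continuous, and it vanishes outside $K$. The last assertion follows from $Qh=h$ and \eqref{pqtrace}.
\end{proof}

\subsection{The lowest hidden eigenvalue}\label{sec34}

The next lemma says that the lowest odd eigenfunction is larger on the two outer branches of the tree than on the two inner ones. The proof is a reflection argument in the variable $s$.

\begin{lemma}\label{ground}
The lowest eigenvalue $\kappa$ of the restriction of $\fa_0$ to $\ran P$ is simple, and a corresponding eigenfunction $v$ satisfies
\begin{equation*}
\int_\Gamma\chi|v|^2\,d\mu>0.
\end{equation*}
\end{lemma}

\begin{proof}
Define a family $\sfs$ by $\sfs_\alpha(t,s)=s$ for $\alpha=\emptyset,\langle j\rangle$, and by
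\begin{equation*}
\sfs_i(t,s)=s_i+(1-t)s/4,\qquad \sfs_{iw}(t,s)=s_i,\quad w\neq\emptyset.
\end{equation*}
It satisfies \eqref{match} and $R\sfs=-\sfs$. With the value $s_i$ on $\Gamma_i$ it is a continuous function on $K^\circ$. The open subsets
\begin{equation*}
O=\{\sfs>0\},\qquad O'=\{\tfrac12<\sfs<1\}
\end{equation*}
of $K^\circ$ are connected. Indeed, their parts in each box are connected, and the parts in the two boxes of the empty word meet in the plane $z=0$. Every other nonempty part is joined through the face $t=0$ to the part in the preceding box, and points of $\Gamma$ are limits of points of boxes. Note that $\Gamma_4\subset O'$, and that all points with $\sfs\in\{0,\frac12,1\}$ lie in boxes with index $\emptyset$ or $\langle j\rangle$. We shall use repeatedly that a continuous $H^1$-function which vanishes on the boundary of a bounded open set belongs to $H_0^1$ of that set.

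\smallskip\noindent{\bf Step 1.}
Let $v\neq0$ be a real eigenfunction for $\kappa$. Since $P$ is hidden, $-\dv a_0\nabla v=\kappa v$ holds in $B$. So $v$ is continuous, and it vanishes on $\{\sfs=0\}$ and outside $K^\circ$. The function $(\sgn\sfs)|v|$ thus belongs to $H^1(B)\cap\ran P$ and has the same Rayleigh quotient as $v$. It is therefore an eigenfunction, and by Harnack's inequality it is positive in $O$. Hence $v$ has a strict sign in $O$. Two odd functions with this property cannot be orthogonal, so $\kappa$ is simple. We choose $v>0$ in $O$.

\smallskip\noindent{\bf Step 2.}
The function $u=|v|$ is an even element of $\cV$. Put $d=2Qu=u-Ju$. By Lemma~\ref{pqlemma}, $d$ is continuous and belongs to $H^1(B)$.

Let $\varphi\in C_0^\infty(O')$. Then $E\varphi$ vanishes where $\sfs\in\{0,\pm1\}$, so $Q\varphi$ vanishes on $\{\sfs=0\}$. Consequently $\psi=(\sgn\sfs)Q\varphi$ belongs to $H^1(B)$, and
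\begin{equation*}
\fa_0[d,\varphi]=2\fa_0[u,Q\varphi]=2\fa_0[v,\psi]=2\kappa(v,\psi)=\kappa(d,\varphi).
\end{equation*}
Thus $d$ solves the eigenvalue equation in $O'$. By \eqref{jeven} we have $d=0$ on $\{\sfs=\frac12\}$ and $d=v>0$ on $\{\sfs=1\}$. Also $d=0$ on $\partial K$.

Let $d_-$ be equal to $\max\{-d,0\}$ in $O'$ and to zero elsewhere. Then $d_-\in H_0^1(O')\cap\cV$, and testing the equation with $d_-$ gives $\fa_0[d_-]=\kappa\Vert d_-\Vert^2$. The function $Rd_-=(I-2P)d_-$ has the same norm and energy as $d_-$, and it vanishes in $O$. Hence $f=d_--Rd_-\in\ran P$ satisfies $\fa_0[f]=\kappa\Vert f\Vert^2$, and so $f$ is a multiple of $v$. But $f$ vanishes on $\{0<\sfs<\frac12\}$. It follows that $d_-=0$.

Thus $d\geq0$ in $O'$, and $d>0$ near $\{\sfs=1\}$. By Harnack's inequality $d>0$ throughout $O'$. In particular $u>Ju\geq0$ on $\Gamma_4$, and since $u$ is even,
\begin{equation*}
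\int_\Gamma\chi|v|^2\,d\mu=2\int_{\Gamma_4}\bigl(u^2-(Ju)^2\bigr)\,d\mu>0.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{model}]
Let $c$ be a real continuous function in $H^1(B)$ which is bounded, and let $u$ be Lipschitz. The product rule gives
\begin{equation}\label{product}
\fa_0[cu]=\int_Bc^2a_0\nabla u\cdot\nabla\bar u\,dx+\fa_0\bigl[c,c|u|^2\bigr].
\end{equation}
For $c=h$ the last term equals $\int_\Gamma\chi h|u|^2d\mu$ by \eqref{heq}. In view of \eqref{trace}, multiplication by $h$ is therefore bounded in $H^1(B)$. So for small $\eps$ we have $c_\eps\geq\frac12$, and multiplication by $c_\eps$ is an isomorphism of $H^1(B)$.

For $c=c_\eps$ the last term in \eqref{product} equals $\eps\int_\Gamma\chi c_\eps|u|^2d\mu$. By density, the form in \eqref{bdef} is
\begin{equation}\label{bpot}
\fb_\eps[u]=\fa_0[u]+\int_\Gamma V_\eps|u|^2\,d\mu,\qquad V_\eps=-\frac{\eps\chi}{1+\eps h}.
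\end{equation}
By \eqref{chi} and Lemma~\ref{hlemma} we have $RV_\eps=V_\eps$ and $JV_{-\eps}=V_\eps$ on $\Gamma$. The first identity, together with Lemma~\ref{pqlemma}, proves (i).

If $Pu=0$, then $u\vert_\Gamma$ is even, and by \eqref{pqtrace} the trace of $(I-2Q)u$ is $J(u\vert_\Gamma)$. Moreover $\fa_0[(I-2Q)u]=\fa_0[u]$, because $Q$ is hidden. Now $JV_{-\eps}=V_\eps$ proves (ii).

By \eqref{trace} and \eqref{bpot} the forms $\fb_\eps$ on $H^1(B)\cap\ran P$ are a holomorphic family with constant form domain. As $\kappa(0)$ is simple, $\kappa(\eps)$ is analytic near $0$; see \cite[Chapter~VII, \S4]{K}. With the normalized eigenfunction $v$ from Lemma~\ref{ground},
\begin{equation*}
\kappa'(0)=-\int_\Gamma\chi|v|^2\,d\mu<0.
\end{equation*}
This is (iii).
\end{proof}

\section{Elliptic PDEs with a common Weyl function}\label{sec4}

\subsection{Nonuniqueness in Gel'fand's problem}

We can now state and prove the main result. The objects which belong to a coefficient $a^\sigma$ carry the superscript $\sigma$.

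\begin{theorem}\label{main}
Let $n\geq3$ and let $B\subset\dR^n$ be a ball. There are coefficients $a^\sigma$ on $\dR^n$, $\sigma\in\{+,-\}^\dN$, with $a^\sigma=I$ outside $B$ and with ellipticity bounds depending only on $n$, such that the following holds for every bounded Lipschitz domain $\Omega\supset\overline B$ and all $\sigma\neq\sigma'$.
\begin{enumerate}
\item[\rm(i)] For every $\lambda\in\dC$ the $H^1$-solutions of $(\ell^\sigma-\lambda)f=0$ and of $(\ell^{\sigma'}-\lambda)f=0$ in $\Omega$ have the same Cauchy data on $\partial\Omega$. In particular,
\begin{equation*}
\Lambda^\sigma(\lambda)=\Lambda^{\sigma'}(\lambda),\qquad\lambda\in\rho(T_D^\sigma)\cap\rho(T_D^{\sigma'}).
\end{equation*}
\item[\rm(ii)] The eigenvalue sequences of $T_D^\sigma$ and $T_D^{\sigma'}$, repeated according to multiplicity, are different. In particular, these operators are not unitarily equivalent.
\end{enumerate}
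\end{theorem}

\begin{proof}
In the first two steps we construct two related pairs on a model ball $B_*\subset\dR^n$. In the third step rescaled copies of them are placed in $B$.

\smallskip\noindent{\bf Step 1.}
We show that Theorem~\ref{model} holds in every dimension $n>3$. Let $B_3$ be the ball from that theorem and let $\dT=\dR/2\pi\mathbb Z$. For $x_1>-b$ the map
\begin{equation*}
(x_1,\vartheta)\mapsto\sqrt{2(x_1+b)}\,(\cos\vartheta,\sin\vartheta),\qquad\vartheta\in\dT,
\end{equation*}
is an area preserving embedding. Applying it $n-3$ times, with large values of $b$, gives a smooth volume preserving embedding of $\overline{B_3}\times\dT^{n-3}$ into a ball $B_*\subset\dR^n$. Denote the image by $\mathcal T$ and the product coordinates on it by $(x,\vartheta)$.

On $\mathcal T$ take the coefficient with energy density $a_0\nabla_xu\cdot\nabla_x\bar u+|\nabla_\vartheta u|^2$, and on $B_*\setminus\mathcal T$ take the identity. Let $P$ and $Q$ act in the variable $x$, regard $h$ as a function of $x$, and extend all three by zero. The new form \eqref{bdef} is
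\begin{equation*}
\int_{\dT^{n-3}}\fb_\eps[u(\cdot,\vartheta)]\,d\vartheta+\int_{\mathcal T}|\nabla_\vartheta u|^2+\int_{B_*\setminus\mathcal T}|\nabla u|^2.
\end{equation*}
Hence the assertions of Theorem~\ref{model} persist, with $K\times\dT^{n-3}$ in place of $K$. The lowest eigenvalue on $\ran P$ is attained by functions independent of $\vartheta$, so it is still $\kappa(\eps)$. We keep the notation of Theorem~\ref{model} for the new objects, and we put $B_*=B_3$ if $n=3$.

\smallskip\noindent{\bf Step 2.}
Choose a nonnegative $\phi\in C_0^\infty(B_*\setminus K)$ with $\int\phi=\int h^2$. Fix $\eps>0$ so small that Theorem~\ref{model} applies to $\pm\eps$, that $c_{\pm\eps}\geq\frac12$ and $\eps^2\phi\leq\frac12$, and that $\kappa(\eps)\neq\kappa(-\eps)$. We have $\int h=(h,Q1)=0$. Therefore the positive H\"older continuous functions $c_{\pm\eps}^2-\eps^2\phi$ have integral $|B_*|$.

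The theorem of B.~Dacorogna and J.~Moser \cite[Theorem~1]{DM90} states that every positive H\"older continuous function on a closed ball with mean value one is the Jacobian determinant of a $C^1$-diffeomorphism of the closed ball which fixes the boundary pointwise. Let $\Psi_\pm$ be such diffeomorphisms of $\overline{B_*}$ with $\det\Psi_\pm'=c_{\pm\eps}^2-\eps^2\phi$. Define coefficients $a^\pm$ and operators $W_\pm$ by
\begin{equation*}
a^\pm\circ\Psi_\pm=\frac{c_{\pm\eps}^2\,\Psi_\pm'\,a_0\,(\Psi_\pm')^\top}{\det\Psi_\pm'},\qquad
W_\pm u=\Bigl(\frac u{c_{\pm\eps}}\Bigr)\circ\Psi_\pm^{-1}.
\end{equation*}
Since $c_{\pm\eps}=1$ on the support of $\phi$, the operators $W_\pm$ are unitary from
\begin{equation*}
\mathcal H=L^2\bigl(B_*,(1-\eps^2\phi)\,dx\bigr)
\end{equation*}
onto $L^2(B_*)$. They are isomorphisms of $H^1(B_*)$ which preserve boundary values. By \eqref{bdef} and the change of variables formula,
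\begin{equation*}
\fa^\pm[W_\pm u]=\fb_{\pm\eps}[u],\qquad u\in H^1(B_*).
\end{equation*}

As $\phi=0$ on $K$, the projections $P$ and $Q$ are also orthogonal in $\mathcal H$. Put
\begin{equation*}
P^\pm=W_\pm PW_\pm^{-1},\qquad U=W_-(I-2Q)W_+^{-1}.
\end{equation*}
By Theorem~\ref{model}\,(i), $P^\pm$ is hidden for $a^\pm$. By Theorem~\ref{model}\,(ii) and $PQ=0$, the operator $U$ relates $(a^+,P^+)$ to $(a^-,P^-)$. The lowest eigenvalues on $\ran P^\pm$ are $\kappa(\pm\eps)$. After a similarity we may assume that $B_*$ is the unit ball. We denote the two lowest eigenvalues, which are still different, by $\kappa^\pm$.

\smallskip\noindent{\bf Step 3.}
Choose pairwise disjoint balls $B_k\subset B$ with centres $x_k$ and radii $\varrho_1>\varrho_2>\cdots$. For $\sigma=(\sigma_k)\in\{+,-\}^\dN$ define
\begin{equation*}
a^\sigma(x)=a^{\sigma_k}\bigl((x-x_k)/\varrho_k\bigr),\qquad x\in B_k,
\end{equation*}
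and $a^\sigma=I$ elsewhere. Let $P^\sigma$ be the orthogonal sum of the rescaled projections $P^{\sigma_k}$. Given $\sigma$ and $\sigma'$, let $U^{\sigma\sigma'}$ act in $L^2(B_k)$ as the rescaled operator $U$, $U^{-1}$ or $I$ which relates the pair with sign $\sigma_k$ to the pair with sign $\sigma'_k$. Outside the balls $B_k$ let it be the identity.

By \eqref{scale} the operators $P^\sigma$ and $(U^{\sigma\sigma'})^{\pm1}-I$ map $H^1(B)$ into $H_0^1(B)$. The identities for the forms hold on each $B_k$ and can be summed. Hence $(a^\sigma,P^\sigma)$ and $(a^{\sigma'},P^{\sigma'})$ are related on $B$. Assertion (i) now follows from Proposition~\ref{criterion}\,(i), applied in both directions.

For (ii) note that
\begin{equation*}
N_{P^\sigma}(\lambda)=\sum_lN_{P^{\sigma_l}}(\varrho_l^2\lambda).
\end{equation*}
Let $k$ be the first index with $\sigma_k\neq\sigma_k'$, and let $\lambda=\varrho_k^{-2}\min\{\kappa^+,\kappa^-\}$. The terms with $l<k$ are the same for $\sigma$ and $\sigma'$, and the terms with $l>k$ vanish. The term with $l=k$ is nonzero for exactly one of the two sequences. So $N_{P^\sigma}(\lambda)\neq N_{P^{\sigma'}}(\lambda)$, and Proposition~\ref{criterion}\,(iii) gives (ii).
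\end{proof}

\begin{remark}
The coefficients $a^\sigma$ are matrix-valued and discontinuous, and the theorem makes no assertion about scalar coefficients, continuous coefficients, or Laplace--Beltrami operators. The metrics $(a^+)^{-1}$ and $(a^-)^{-1}$ in Step~2 are isometric, since their pull-backs under $\Psi_\pm$ both equal $(1-\eps^2\phi)a_0^{-1}$. The two operators differ in the measure carried by this metric space. We do not know whether the Weyl function always determines the metric itself.
\end{remark}

\subsection{Eigenvalue dependent boundary conditions and the wave equation}

Proposition~\ref{criterion}\,(i) compares solutions in a full neighbourhood of $\partial\Omega$. It therefore applies to every boundary condition and gives the next corollary.

\begin{corollary}
Let $\Omega$ and $a^\sigma$ be as in Theorem~\ref{main}. Let $\tau$ be an arbitrary function on a set $\mathcal D\subset\dC$ whose values are operators from $H^{1/2}(\partial\Omega)$ to $H^{-1/2}(\partial\Omega)$. For $\lambda\in\mathcal D$ and $g\in L^2(\Omega)$ vanishing in $B$ consider the problem
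\begin{equation*}
(\ell^\sigma-\lambda)f=g\qquad\text{and}\qquad\tau(\lambda)f\vert_{\partial\Omega}=\frac{\partial f}{\partial\nu}\Big\vert_{\partial\Omega},\qquad f\in H^1(\Omega).
\end{equation*}
Its solvability, and the set of restrictions of its solutions to $\Omega\setminus B$, do not depend on $\sigma$.
\end{corollary}

For example, the problem with $\tau(\lambda)=\lambda$ is linearized by the selfadjoint operator $\widetilde A^\sigma$ in $L^2(\Omega)\oplus L^2(\partial\Omega)$ which corresponds to the form $\fa^\sigma$ on the pairs $\{u,u\vert_{\partial\Omega}\}$, $u\in H^1(\Omega)$. This operator has compact resolvent, and the proof of Proposition~\ref{criterion} applies to it without change. Thus the resolvents of all $\widetilde A^\sigma$ have the same compression onto $L^2(\Omega\setminus B)\oplus L^2(\partial\Omega)$ for nonreal $\lambda$, although no two of these operators are unitarily equivalent.

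Finally, Proposition~\ref{criterion}\,(ii) yields the time-dependent form of the result. Here the domain may be unbounded.

\begin{corollary}\label{wave}
Let $\Omega\supset\overline B$ be any open subset of $\dR^n$, $n\geq3$, for instance $\Omega=\dR^n$. Let $u_0\in H_0^1(\Omega)$ and $u_1\in L^2(\Omega)$ vanish in $B$, and let $u^\sigma$ be the solution of
\begin{equation*}
\partial_t^2u^\sigma+T_D^\sigma u^\sigma=0,\qquad u^\sigma(0)=u_0,\quad\partial_tu^\sigma(0)=u_1.
\end{equation*}
Then the restriction of $u^\sigma$ to $\dR\times(\Omega\setminus B)$ does not depend on $\sigma$. The same is true, for their respective time intervals, of the heat equation and the Schr\"odinger equation.
\end{corollary}

\begin{thebibliography}{99}

\bibitem{ACM19} G.~Alberti, G.~Crippa and A.L.~Mazzucato, Exponential self-similar mixing by incompressible flows, J. Amer. Math. Soc. 32 (2019), 445--490.

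\bibitem{AKKLT04} M.~Anderson, A.~Katsuda, Y.~Kurylev, M.~Lassas and M.~Taylor, Boundary regularity for the Ricci equation, geometric convergence, and Gel'fand's inverse boundary problem, Invent. Math. 158 (2004), 261--321.

\bibitem{ALP05} K.~Astala, M.~Lassas and L.~P\"aiv\"arinta, Calder\'on's inverse problem for anisotropic conductivity in the plane, Comm. Partial Differential Equations 30 (2005), 207--224.

\bibitem{B08} J.~Behrndt, A class of nonlinear elliptic boundary value problems, arXiv:0812.4117.

\bibitem{BR12} J.~Behrndt and J.~Rohleder, An inverse problem of Calder\'on type with partial data, Comm. Partial Differential Equations 37 (2012), 1141--1159.

\bibitem{BR15} J.~Behrndt and J.~Rohleder, Spectral analysis of selfadjoint elliptic differential operators, Dirichlet-to-Neumann maps, and abstract Weyl functions, Adv. Math. 285 (2015), 1301--1338; arXiv:1404.0922.

\bibitem{Be87} M.I.~Belishev, An approach to multidimensional inverse problems for the wave equation, Dokl. Akad. Nauk SSSR 297 (1987), 524--527.

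\bibitem{BK92} M.I.~Belishev and Y.~Kurylev, To the reconstruction of a Riemannian manifold via its spectral data (BC-method), Comm. Partial Differential Equations 17 (1992), 767--804.

\bibitem{Bu86} P.~Buser, Isospectral Riemann surfaces, Ann. Inst. Fourier 36 (1986), 167--192.

\bibitem{DM90} B.~Dacorogna and J.~Moser, On a partial differential equation involving the Jacobian determinant, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990), 1--26.

\bibitem{DHKN24} T.~Daud\'e, B.~Helffer, N.~Kamran and F.~Nicoleau, Global counterexamples to uniqueness for a Calder\'on problem with $C^k$ conductivities, preprint, 2024.

\bibitem{DKN20} T.~Daud\'e, N.~Kamran and F.~Nicoleau, On nonuniqueness for the anisotropic Calder\'on problem with partial data, Forum Math. Sigma 8 (2020), e7.

\bibitem{D03} N.~Depauw, Non unicit\'e des solutions born\'ees pour un champ de vecteurs BV en dehors d'un hyperplan, C. R. Math. Acad. Sci. Paris 337 (2003), 249--252.

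\bibitem{F01} N.~Filonov, Second-order elliptic equation of divergence form having a compactly supported solution, J. Math. Sci. 106 (2001), 3078--3086.

\bibitem{Ge57} I.M.~Gel'fand, Some aspects of functional analysis and algebra, Proceedings of the International Congress of Mathematicians (Amsterdam, 1954), Vol.~1, North-Holland, 1957, 253--276.

\bibitem{GT} D.~Gilbarg and N.S.~Trudinger, Elliptic Partial Differential Equations of Second Order, 2nd ed., Springer, 1983.

\bibitem{GKLU07} A.~Greenleaf, Y.~Kurylev, M.~Lassas and G.~Uhlmann, Full-wave invisibility of active devices at all frequencies, Comm. Math. Phys. 275 (2007), 749--789.

\bibitem{GLU03} A.~Greenleaf, M.~Lassas and G.~Uhlmann, On nonuniqueness for Calder\'on's inverse problem, Math. Res. Lett. 10 (2003), 685--693.

\bibitem{K} T.~Kato, Perturbation Theory for Linear Operators, 2nd ed., Springer, 1976.

\bibitem{M74} K.~Miller, Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients, Arch. Rational Mech. Anal. 54 (1974), 105--117.

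\bibitem{OAI26} OpenAI, preprint on nonuniqueness for bounded measurable scalar conductivities in three dimensions, 2026 (quoted from memory).

\bibitem{O18} E.M.~Ouhabaz, A ``milder'' version of Calder\'on's inverse problem for anisotropic conductivities and partial data, J. Spectr. Theory 8 (2018), 435--457.

\bibitem{P63} A.~Pli\'s, On non-uniqueness in Cauchy problem for an elliptic second order differential equation, Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. 11 (1963), 95--100.

\bibitem{T95} D.~Tataru, Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem, Comm. Partial Differential Equations 20 (1995), 855--884.

\end{thebibliography}

\end{document}
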